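\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Tr}{\mathbf{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\SL}{\mathrm{SL}_n}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\title{Traces of honeycomb webs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the asymptotics of the web-trace of a long honeycomb $n$-multiweb on an annulus, for all $n\ge3$ and all flat $\SL$-local systems with positive eigenvalues. For $n=3$ this proves Baxter's 1970 formula for the entropy of edge-$3$-colorings of the honeycomb, along with the predicted central charge and stiffness. The same argument proves the thermodynamic Bethe ansatz equations for the $\mathrm{SU}(n)$ Heisenberg antiferromagnet at every temperature.
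\end{abstract}

\section{Introduction}

\subsection{Honeycomb multiwebs}\label{intro}

Fix $n\ge3$ and positive integers $L,M$. In an annulus draw $M$ concentric circles, oriented counterclockwise, and $2L$ radial segments crossing all of them. Number the segments in cyclic order. Orient the odd ones outward and the even ones inward, and join segment $2j-1$ to segment $2j$ at both ends. Now replace each crossing by a white vertex, which receives the two incoming strands, and a black vertex, which emits the two outgoing strands. Join these two vertices by an edge of multiplicity $n-2$.

The result $m_{L,M}$ is an \emph{$n$-multiweb}: a bipartite graph whose edge multiplicities add up to $n$ at each vertex. Away from the two ends of the annulus all its faces are hexagons. For $n=3$ it is a cylindrical piece of the honeycomb.

Douglas, Kenyon and Shi \cite{DKS} attached a trace to every multiweb with an $\SL$-local system. They proved that the traces of all multiwebs in a planar graph add up to a Kasteleyn determinant. No such formula is known for one large multiweb, and they point out how little is understood about its trace. When $n=3$, skein relations remove bigons and squares, so the basic case is a web made of hexagons.

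Write $\Tr(m_{L,M},A)$ for the trace when the local system is flat, with monodromy $A$ around the annulus. Put
$$\kappa_n=\frac{\Gamma(1/n)}{\Gamma(2/n)\,\Gamma(1-1/n)}.$$
Our main result is the following; see Theorem \ref{main}.

\bigskip
\noindent{\bf Theorem.} \emph{Let $A\in\SL(\R)$ have eigenvalues $e^{\xi_1},\dots,e^{\xi_n}$ with $\xi\in\R^n$. The limit $\Lambda_L(A)=\lim_{M\to\infty}\Tr(m_{L,M},A)^{1/M}$ exists and satisfies
$$\kappa_n^{2L}\le\Lambda_L(A)\le\tr(A)\,\kappa_n^{2L}$$
for every $L$. As $L\to\infty$,
$$\log\Lambda_L(A)=2L\log\kappa_n+\frac1{2L\sin(2\pi/n)}\left(\frac{\pi(n-1)}6+\frac{|\xi|^2}{2\pi}\right)+o\!\left(\frac1L\right).$$}

If each crossing is drawn as a unit rhombus with angle $2\pi/n$, the annulus is a flat cylinder of length $M$ and circumference $2L\sin(2\pi/n)$. For $n=3$ this is the regular embedding of the honeycomb. The second term is then the one expected of a conformal field theory of central charge $n-1$. Its dependence on $A$ agrees with that of the Kasteleyn determinant in \cite{DKS}. On a long cylinder, one honeycomb web therefore responds to a local system as the entire $n$-dimer model does (Section \ref{annulus}).

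\subsection{Colorings}

For the identity connection the trace counts edge-$n$-colorings. When $n=3$ these are also the four-colorings of the triangular lattice, up to a factor $4$, and the ground states of the three-state Potts antiferromagnet on the kagome lattice. Their growth rate per face is
$$\kappa_3=\frac{3\,\Gamma(1/3)^3}{4\pi^2}=1.46099\ldots$$
(Corollary \ref{plane}). Baxter \cite{Bax} obtained this value from a nested Bethe ansatz, assuming a form for the Bethe roots of the leading eigenvector. The connection with $\mathfrak{sl}_3$ is due to Reshetikhin \cite{Res}. The central charge and the Gaussian behavior of the height function were predicted in \cite{BSY,KH}. We know of no earlier proof of any of these predictions.

In rank one much more is known. The Bethe ansatz for the six-vertex model has been justified \cite{Koz,DKKMT}. Convergence to $\mathrm{CLE}_4$ was recently shown for half-plane double dimers \cite{OAI} and for the $q=4$ random-cluster model \cite{ADHLM}.

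Our proof does not use Bethe roots. It follows the route of Kl\"umper and Pearce \cite{KP} and of \cite{Klu,JKS,Tsu}, from fusion relations to integral equations and dilogarithms. That route rests on a hypothesis, supported in those papers by numerical evidence, that an infinite family of eigenvalues has no zeros in a strip. We prove the hypothesis (Theorem \ref{zeros}). We then control the infinite system of integral equations by a maximum principle. For uniqueness in finite systems of this kind, see \cite{HR}.

The limit $M\to\infty$ is taken first throughout. We do not obtain the scaling limit at fixed aspect ratio, or convergence of the height function to a free field. Nor do we solve the problem in \cite{DKS} of extracting the coefficients of reduced webs on a pair of pants.

\subsection{Spin chains}

The proof deforms the honeycomb through a family of vertex models with a parameter $\theta\in[0,1]$. As $\theta\to0$ this family becomes the $\mathrm{SU}(n)$ Heisenberg antiferromagnet, and we obtain its free energy at all temperatures (Theorem \ref{chain}). For $n=2$ the answer is given by the equations of Gaudin and Takahashi \cite{Gau,Tak}, originally derived from the string hypothesis. A rigorous treatment of that case at high temperature is in \cite{GGKS}. For general $n$ we also confirm Sutherland's ground state energy \cite{Sut}.

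\section{Background}

\subsection{Traces and colorings}\label{colorings}

We use positive cilia, in the sense of \cite{DKS}. The trace is a conjugation-invariant polynomial in $A$, so we may assume
$$A=\mathrm{diag}(e^{\xi_1},\dots,e^{\xi_n}),\qquad \xi_1\ge\dots\ge\xi_n,\qquad \textstyle\sum\xi_c=0.$$
Call $A$ \emph{regular} if the inequalities are strict. Place $A$ on the $M$ edges that cross a fixed ray between segments $2L$ and $1$. By \cite[Section 3]{DKS}, the trace is the sum over edge-$n$-colorings of the product of the factors $e^{\xi_c}$, where $c$ runs over the colors of these $M$ edges.

More generally, color the strands between crossings so that at each crossing the incoming pair of colors equals the outgoing pair. Give a crossing the weight
$$1-\theta\ \text{ if the colors agree},\qquad \theta\ \text{ if they differ and go straight},\qquad 1\ \text{ if they differ and turn}.$$
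Let $Z_M$ be the total weight, including the factors $e^{\xi_c}$. At $\theta=1$ we have $Z_M=\Tr(m_{L,M},A)$. From now on $n\ge2$ and $0\le\theta\le1$, with the single exception $(n,\theta)=(2,1)$.

\subsection{Characters}

Let $V=\C^n$. For $0\le a\le n$ and $s\ge0$, let $W_{a,s}$ be the irreducible representation of $\mathrm{GL}_n$ whose Young diagram has $a$ rows of length $s$. Let $\chi_{a,s}>0$ be its character at $A$, and put $\chi_{a,-1}=0$ for $0<a<n$. Then $\chi_{0,s}=\chi_{n,s}=\chi_{a,0}=1$, and the Jacobi--Trudi formula gives
\be\label{Q}
\chi_{a,s}^2=\chi_{a+1,s}\chi_{a-1,s}+\chi_{a,s+1}\chi_{a,s-1}\qquad(0<a<n,\ s\ge0).
\ee
The ratios $\chi_{a,s}/\chi_{a,s-1}$, $s\ge1$, are bounded above and away from zero. This follows from $W_{a,s}\subset W_{a,s-1}\otimes W_{a,1}$ and $W_{a,s-1}\subset W_{a,s}\otimes W_{a,1}^*$.

Put $\eta_a=\xi_1+\dots+\xi_a$. If $A$ is regular, the Weyl character formula gives constants $c_a,\epsilon>0$ with
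\be\label{weyl}
\chi_{a,s}=c_a\,e^{s\eta_a}\bigl(1+O(e^{-\epsilon s})\bigr).
\ee

\subsection{Fusion relations}

Let $E_{cd}$ be the generators of $\mathfrak{gl}_n$ acting on $W_{a,s}$, and let $e_{cd}$ be the matrix units of $V$. We use a real orthonormal weight basis of $W_{a,s}$, in which $E_{cd}^T=E_{dc}$. On $W_{a,s}\otimes V$ define
$$\Omega=\sum_{c,d}E_{cd}\otimes e_{dc},\qquad \Lc(v)=v+\Omega-\frac{s-a}2 .$$
The eigenvalues of $\Omega$ are the contents of the boxes that can be added to the diagram, so they lie in $\{s,-a\}$. Hence
\be\label{inv}
\Lc(v)\Lc(-v)=\frac{(s+a)^2}4-v^2 .
\ee
For $a=s=1$ we have $\Lc(v)=v+P$, where $P$ swaps the two factors. We write $\Lc^t$ for the transpose in the factor $V$. It equals the transpose in the factor $W_{a,s}$.

Let $W_{a,s}(v)$ be the evaluation module of the Yangian of $\mathfrak{gl}_n$ on which the generating matrix $\mathsf L(u)$ acts as $1+\Omega/(u+v-\frac{s-a}2)$. On a tensor product of modules, $\mathsf L(u)$ acts as the product of the two matrices. We use one classical result from integrable systems.

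\begin{thm}[\cite{BR,KNS}]\label{fusion}
The classes of the $W_{a,s}(v)$ commute in the Grothendieck ring of the Yangian. For $0<a<n$ and $s\ge1$,
$$[W_{a,s}(v+\tfrac12)]\,[W_{a,s}(v-\tfrac12)]=[W_{a+1,s}(v)]\,[W_{a-1,s}(v)]+[W_{a,s+1}(v)]\,[W_{a,s-1}(v)].$$
\end{thm}

Any function of one of the four quantities $v\pm\frac s2\pm\frac a2$ contributes the same factor to all three products in this relation. We call a product of such functions a \emph{gauge factor}.

\section{Transfer matrices}

\subsection{Definition}

Attach a copy of $V$ to each radial segment. On $V^{\otimes2L}$ define
$$T_{a,s}(x)=\tr_{W_{a,s}}\Bigl(A\,\Lc_1(ix-\theta)\,\Lc_2(-ix-\theta)^t\cdots\Lc_{2L-1}(ix-\theta)\,\Lc_{2L}(-ix-\theta)^t\Bigr),$$
where the subscript of $\Lc$ indicates the copy of $V$. These are fused versions of Suzuki's quantum transfer matrix \cite{Suz}. Each is a polynomial in $x$ with leading term $\chi_{a,s}x^{2L}$. On the boundary of the index set they are scalars:
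\be\label{bdry}
\begin{gathered}
T_{0,s}=\bigl(x^2+(\tfrac s2+\theta)^2\bigr)^L,\qquad T_{n,s}=\bigl(x^2+(\tfrac{s+n}2-\theta)^2\bigr)^L,\\
T_{a,0}=\bigl(x^2+(\tfrac a2-\theta)^2\bigr)^L .
\end{gathered}
\ee

\begin{prop}\label{hirotaprop}
The operators $T_{a,s}(x)$ commute. For $0<a<n$ and $s\ge1$,
\be\label{hirota}
T_{a,s}(x+\tfrac i2)\,T_{a,s}(x-\tfrac i2)=T_{a+1,s}(x)\,T_{a-1,s}(x)+T_{a,s+1}(x)\,T_{a,s-1}(x).
\ee
If $J$ reverses the order of the $2L$ factors, then $J\,T_{a,s}(x)\,J=T_{a,s}(-x)$.
\end{prop}

\begin{proof}
To a Yangian module $W$ associate the operator
$$\tr_W\Bigl(A\,\mathsf L_1(-\theta)\,(\mathsf L_2(\theta)^{-1})^t\cdots\mathsf L_{2L-1}(-\theta)\,(\mathsf L_{2L}(\theta)^{-1})^t\Bigr).$$
This is additive in short exact sequences. It is also multiplicative in tensor products, since inversion and transposition each reverse the order of a product. By \eqref{inv}, for generic $x$ its value on $W_{a,s}(ix)$ is $T_{a,s}(x)$ times a gauge factor. Theorem \ref{fusion} now gives the first two claims for generic arguments, and hence for all.

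For the last claim, transpose the product under the trace in the factor $W_{a,s}$. This reverses the order of the factors and exchanges $\Lc$ with $\Lc^t$.
\end{proof}

\subsection{The leading eigenvector}

A \emph{state} is a sequence of $2L$ colors, viewed as a basis vector of $V^{\otimes 2L}$. It is \emph{balanced} if each color occurs equally often in odd and in even positions. The balanced states span the zero weight space $\Hc$ of $(V\otimes V^*)^{\otimes L}$, which is preserved by $J$ and by every $T_{a,s}(x)$.

Let $T=T_{1,1}(0)$, and let $\Lambda$ be its spectral radius on $\Hc$. Let $u\in\Hc$ be the sum of the states in which positions $2j-1$ and $2j$ agree for all $j$.

\begin{lem}\label{PF}
After a change of signs of the basis of $\Hc$, the matrix $T$ is the transfer matrix for one circle in the model of Section \ref{colorings}. We have $Z_M=\langle u,T^Mu\rangle$. For $0\le\theta<1$ the number $\Lambda$ is an algebraically simple eigenvalue of $T$ on $\Hc$. For $\theta=0$ its eigenvector is $u$.
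\end{lem}

\begin{proof}
The entries of $P-\theta$ are the weights of Section \ref{colorings}, except that two different colors going straight have weight $-\theta$.

For each balanced state, choose arcs in a disk joining every odd position to an even position of the same color. Give the state a sign $-1$ for each crossing of two arcs of different colors. For the states occurring in $u$ we choose disjoint arcs. Cap a colored circle on both sides with these disks. We get closed curves on a sphere, and curves of different colors cross an even number of times. So the sign of the circle's configuration is the product of the signs of its two states. This proves the first two claims.

Let $0<\theta<1$. The diagonal entries are positive, since the circle may keep one color throughout. Suppose that a state has color $c$ in an odd position $j$ and in an even position $k$. One circle can recolor both positions to any color $d$: it has color $c$ from $j$ to $k$ and color $d$ on the rest. These moves connect all balanced states, so the Perron--Frobenius theorem applies.

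For $\theta=0$ all strands turn, so $T$ has rank one. By \eqref{inv} and the form of $u$,
\be\label{start}
T_{a,s}(x)\,u=\chi_{a,s}\Bigl(x^2+\frac{(s+a)^2}4\Bigr)^L u\qquad(\theta=0).
\ee
In particular $Tu=\tr(A)\,u$.
\end{proof}

We also need to read the model one segment at a time. On $V_0\otimes V^{\otimes M}$, where $V_0$ is one more copy of $V$, put
$$\Tc=(P_{01}-\theta)\cdots(P_{0M}-\theta).$$
Let $\Tc_{cd}\in\mathrm{End}(V^{\otimes M})$ be its entries with respect to $V_0$. Outward segments contribute the $\Tc_{cd}$ and inward segments their transposes. Therefore
\be\label{rows}
Z_M=\tr\bigl(A^{\otimes M}X_M^L\bigr),\qquad X_M=\sum_{c,d}\Tc_{cd}\Tc_{cd}^T .
\ee

\begin{lem}\label{growth}
For $0\le\theta\le1$ we have $Z_M^{1/M}\to\Lambda$.
\end{lem}

\begin{proof}
Suppose that $0\le X\le X'$ and that both commute with $A^{\otimes M}$. Comparing eigenvalues in each eigenspace of $A^{\otimes M}$ gives $\tr(A^{\otimes M}X^L)\le\tr(A^{\otimes M}X'^L)$. We combine this with the Cauchy--Schwarz inequality
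$$\Bigl(\sum_{k=1}^nB_k\Bigr)\Bigl(\sum_{k=1}^nB_k\Bigr)^T\le n\sum_{k=1}^n B_kB_k^T.$$

For $M+M'$ circles we have $\Tc_{cd}=\sum_k\Tc'_{ck}\otimes\Tc''_{kd}$. So $X_{M+M'}\le nX_M\otimes X_{M'}$, and $n^LZ_M$ is submultiplicative. Thus $\lim Z_M^{1/M}$ exists. It is at most $\Lambda$, because $u\in\Hc$.

Next put $t=\sum_c\Tc_{cc}$. Then $tt^T\le nX_M$. Taking the trace of $T^M$ over all of $V^{\otimes2L}$, we get
$$0\le\tr T^M=\tr\bigl(A^{\otimes M}(tt^T)^L\bigr)\le n^LZ_M.$$
Finally, $\limsup(\tr T^M)^{1/M}$ is the spectral radius of $T$ on $V^{\otimes 2L}$, which is at least $\Lambda$.
\end{proof}

\subsection{Zeros}

Let $\mathbb S=\{x\in\C:|\mathrm{Im}\,x|\le\frac12\}$.

\begin{lem}\label{larges}
Fix $L$, a regular $A$, and $0<a<n$. As $s\to\infty$,
$$\frac{T_{a,s}(x)}{\chi_{a,s}\,(x^2+s^2/4)^L}\longrightarrow\mathrm{Id}\quad\text{on }\Hc,$$
uniformly for $x\in\mathbb S$ and $\theta\in[0,1]$.
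\end{lem}

\begin{proof}
Choose a basis vector $w$ of $W_{a,s}$ at random, giving a vector of weight $\zeta$ the probability $e^{\xi\cdot\zeta}/\chi_{a,s}$. The dimension of $W_{a,s}$ grows polynomially and $A$ is regular. So $\zeta/s$ converges in probability to $(1^a,0^{n-a})$.

The Casimir o\-per\-a\-tor gives $\sum_{c,d}\|E_{cd}w\|^2=as(s+n-a)$. The terms with $c=d$ add up to $|\zeta|^2=as^2+o(s^2)$. Hence $E_{cd}w=o(s)$ in probability for $c\ne d$. The same identity shows that $\|E_{cd}\|=O(s)$.

Put $\varepsilon_c=1$ for $c\le a$ and $\varepsilon_c=-1$ otherwise. The $(c,d)$ entry of $\Lc(\pm ix-\theta)$, or of its transpose, has norm $O(s+|x|)$. It sends $w$ to $\delta_{cd}(\pm ix+\varepsilon_cs/2)\,w+o(s)$, in probability.

Apply this to the $2L$ factors in turn. Up to an error $o((s+|x|)^{2L})$, the matrix $T_{a,s}(x)/\chi_{a,s}$ is diagonal, and its entry at the state $(c_j)$ is
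$$\prod_{j\text{ odd}}\bigl(ix+\varepsilon_{c_j}s/2\bigr)\prod_{j\text{ even}}\bigl(-ix+\varepsilon_{c_j}s/2\bigr).$$
For a balanced state this product is $(x^2+s^2/4)^L$.
\end{proof}

\begin{thm}\label{zeros}
Let $A$ be regular and $0\le\theta\le1$. The operators $T_{a,s}(x)$ have a common eigenvector in $\Hc$ on which $T$ acts by $\Lambda$, and which has the following property. For $0<a<n$ and $s\ge1$, the eigenvalue of $T_{a,s}(x)$ is an even real polynomial with no zeros in $\mathbb S$.
\end{thm}

\begin{proof}
For $\theta<1$, take the real eigenvector of Lemma \ref{PF}. Its eigenvalue is simple, so it is an eigenvector of $J$ and of every $T_{a,s}(x)$, and it varies continuously with $\theta$.

We denote the eigenvalues again by $T_{a,s}(x)$. They are real polynomials in $ix$. They are even by Proposition \ref{hirotaprop}, so they are real polynomials in $x$. Their degree $2L$ and leading coefficient $\chi_{a,s}$ do not depend on $\theta$. Thus their zeros move continuously.

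Let $\Theta$ be the set of $\theta\in[0,1)$ for which none of these polynomials vanishes in $\mathbb S$. By \eqref{start}, $0\in\Theta$. By Lemma \ref{larges} there is an $s_0$, independent of $\theta$, such that no zeros occur in $\mathbb S$ for $s>s_0$. Only finitely many polynomials remain, so $\Theta$ is open.

Now let $\theta$ be a limit of points of $\Theta$. Then no $T_{a,s}$ with $0<a<n$, $s\ge1$ vanishes in the interior of $\mathbb S$, so all of them are positive on $\R$. By \eqref{bdry}, $T_{0,s}$ and $T_{n,s}$ are also positive on $\R$ for $s\ge1$, and $T_{a,0}\ge0$. For real $x$, relation \eqref{hirota} gives
$$\bigl|T_{a,s}(x\pm\tfrac i2)\bigr|^2\ge T_{a+1,s}(x)\,T_{a-1,s}(x)>0 .$$
So there are no zeros on the boundary of $\mathbb S$ either. Hence $\Theta$ is closed, and $\Theta=[0,1)$.

For $\theta=1$, take a subsequential limit of unit eigenvectors. The spectral radius is continuous, and the previous paragraph applies to the limit.
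\end{proof}

\section{Integral equations}

\subsection{A maximum principle}

Let $k(x)=1/(2\cosh\pi x)$, so that $\int k=\frac12$. Let $b=(b_1,\dots,b_{n-1})$ be measurable functions from $\R$ to $[0,1]$. A \emph{solution with boundary values $b$} is a family of functions $f_{a,s}$ on $\R$ such that $f_{0,s}=f_{n,s}=1$, $f_{a,0}=b_a$, and
\be\label{sys}
\log f_{a,s}=k*\log\bigl(f_{a+1,s}f_{a-1,s}+f_{a,s+1}f_{a,s-1}\bigr)\qquad(0<a<n,\ s\ge1).
\ee
We also require that $\log(f_{a,s}(x)/\chi_{a,s})$ be bounded, uniformly in $a$, $x$ and $s\ge1$. By \eqref{Q}, the constants $\chi_{a,s}$ form a solution with $b=1$, and the constants $\chi_{a,s-1}$ form a solution with $b=0$.

\begin{prop}\label{max}
For every $b$ there is exactly one solution. It has the following properties.
\begin{enumerate}
\item[(i)] It is nondecreasing in $b$. In particular $\chi_{a,s-1}\le f_{a,s}\le\chi_{a,s}$.
\item[(ii)] If the $b_a$ are even and nondecreasing in $|x|$, then so are all the $f_{a,s}$.
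\item[(iii)] If $A$ converges and $b$ converges pointwise, then the solutions converge pointwise to the solution for the limiting data.
\end{enumerate}
\end{prop}

\begin{proof}
Let $f,\tilde f$ be solutions with $b\le\tilde b$. For $s\ge1$ put $\delta_{a,s}=\sup_x\log^+(f_{a,s}/\tilde f_{a,s})$, and put $\delta_{a,0}=0$. Equation \eqref{sys} gives
$$2\delta_{a,s}\le\max\bigl(\delta_{a+1,s}+\delta_{a-1,s},\ \delta_{a,s+1}+\delta_{a,s-1}\bigr).$$

Let $\delta_s=\max_a\delta_{a,s}$. We claim that $2\delta_s\le\delta_{s+1}+\delta_{s-1}$. This is clear if $\delta_s=0$. Otherwise take the smallest $a$ with $\delta_{a,s}=\delta_s$. Then $0<a<n$ and the first entry of the maximum is less than $2\delta_s$, which proves the claim. The sequence $\delta_s$ is thus convex, bounded and nonnegative, with $\delta_0=0$. So it vanishes, and $f\le\tilde f$. This proves uniqueness and (i).

For existence, iterate the right side of \eqref{sys}, starting from $\chi_{a,s}$ and keeping $f_{a,0}=b_a$. The iterates decrease and stay above $\chi_{a,s-1}$, so they converge to a solution. Convolution with the symmetric unimodal kernel $k$ preserves the class of even functions that are nondecreasing in $|x|$. This gives (ii).

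By (i) and \eqref{Q}, the function convolved with $k$ in \eqref{sys} lies between $2\log\chi_{a,s-1}$ and $2\log\chi_{a,s}$. Hence the functions $\log f_{a,s}$, $s\ge1$, are Lipschitz, with a constant that does not depend on $s$ or $b$ and is locally bounded in $A$. Now (iii) follows from compactness and uniqueness.
\end{proof}

\subsection{The leading eigenvalue}

Put $\gamma=2\pi/n$. For $0<\theta\le1$ define
\be\label{bdef}
b_a^\theta(x)=\frac{\cosh\gamma x-\cos\gamma(\frac a2-\theta)}{\cosh\gamma x-\cos\gamma(\frac a2+\theta)}
=1-\frac{2\sin(\gamma a/2)\sin\gamma\theta}{\cosh\gamma x-\cos\gamma(\frac a2+\theta)} .
\ee
These functions are even, take values in $[0,1)$, and increase with $|x|$. Define also
$$g_+(p)=n\,\frac{\Gamma(1+\frac{p-\theta}n)}{\Gamma(\frac{p+\theta}n)},\qquad
g_-(p)=\frac{\Gamma(1+\frac{p+\theta}n)}{\Gamma(1+\frac{p-\theta}n)},\qquad \kappa(\theta)=g_+(1)\,g_-(0).$$
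Note that $\kappa(1)=\kappa_n$.

\begin{thm}\label{exact}
Let $f$ be the solution with boundary values $(b^\theta_a)^L$. Then $\Lambda=\kappa(\theta)^{2L}f_{1,1}(0)$.
\end{thm}

\begin{proof}
Both sides are continuous in $A$, so we may assume that $A$ is regular. Consider the gauge factor
$$T^0_{a,s}(x)=\prod_\pm\Bigl[g_+\Bigl(\frac{s+a}2\pm ix\Bigr)\,g_-\Bigl(\frac{s-a}2\pm ix\Bigr)\Bigr]^L .$$
For $0<a<n$ and $s\ge1$ it is holomorphic and nonzero on $\mathbb S$, and positive on $\R$. By Stirling's formula, $T^0_{a,s}(x)\sim(x^2+s^2/4)^L$ as $s+|x|\to\infty$ with $x\in\mathbb S$.

Divide the eigenvalues of Theorem \ref{zeros} by this factor, and call the quotients $f_{a,s}$. They still satisfy \eqref{hirota}. The functional equations of $\Gamma$ give
$$g_+(p)g_-(p)=p+\theta,\qquad g_+(p)g_-(p-n)=p-\theta,\qquad g_+(p)g_-(-p)=(p-\theta)\,\frac{\sin\frac{\pi(p+\theta)}n}{\sin\frac{\pi(p-\theta)}n}.$$
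Comparing with \eqref{bdry}, we find $f_{0,s}=f_{n,s}=1$ and $f_{a,0}=(b_a^\theta)^L$.

For $0<a<n$ and $s\ge1$, the function $f_{a,s}$ has no zeros in $\mathbb S$ and tends to $\chi_{a,s}$ at infinity. So $\log|f_{a,s}|$ is bounded and harmonic on $\mathbb S$. At a real point, the Poisson kernel of either boundary line of $\mathbb S$ is a translate of $k$. Thus \eqref{hirota} becomes \eqref{sys}.

By Lemma \ref{larges}, $f_{a,s}/\chi_{a,s}\to1$ uniformly as $s\to\infty$. Hence $f$ is the solution of Proposition \ref{max}. Finally $T^0_{1,1}(0)=\kappa(\theta)^{2L}$.
\end{proof}

Since $1\le f_{1,1}\le\tr A$, this already determines the growth rate.

\section{Long cylinders}

\subsection{Notation}

Given a solution $f$, put, for $0<a<n$ and $s\ge1$,
$$\tau_{a,s}=\log f_{a,s},\qquad Y_{a,s}=\frac{f_{a,s+1}f_{a,s-1}}{f_{a+1,s}f_{a-1,s}},\qquad \ell_{a,s}=\log(1+Y_{a,s}),$$
and put $\tau_{a,0}=\log b_a$. When the index $a$ is dropped, these are vectors in $\R^{n-1}$. Let $N$ be the adjacency matrix of the path on $\{1,\dots,n-1\}$.

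Equation \eqref{sys} reads $\tau_s=k*(N\tau_s+\ell_s)$. Since $\|N\|<2$, we can solve it:
\be\label{green}
\tau_s=G*\ell_s,\qquad G=\sum_{j\ge0}N^j\,k^{*(j+1)} .
\ee
The kernel $G$ is even, integrable and symmetric, and it commutes with $N$. Its Fourier transform is $(2\cosh\frac\omega2-N)^{-1}$. The first row of this matrix has entries $\sinh\frac{(n-a)\omega}2/\sinh\frac{n\omega}2$. Therefore
\be\label{G1}
G_{1a}(x)=\frac1n\,\frac{\sin(\gamma a/2)}{\cosh\gamma x-\cos(\gamma a/2)} .
\ee

\subsection{The universal term}

\begin{prop}\label{univ}
Let $A$ be regular. Let $\mu_a:\R\to(0,\infty]$ be continuous even functions which are finite, $C^1$ and decreasing on $(0,\infty)$ and tend to $0$ at infinity. Suppose that $-\mu_a'(x)/G_{1a}(x)\to\nu>0$ as $x\to\infty$, with the same $\nu$ for all $a$. Let $f$ be the solution with boundary values $e^{-\lambda\mu_a}$. Then
$$\lim_{\lambda\to\infty}\lambda\log f_{1,1}(0)=\frac1\nu\left(\frac{\pi^2(n-1)}3+|\xi|^2\right).$$
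\end{prop}

\begin{proof}
Below, $o(1)$ refers to $\lambda\to\infty$ with all indices fixed. Constants $C$ do not depend on $\lambda$ or $s$. We write $[\phi]=\phi(\infty)-\phi(0)$.

\medskip
\noindent\emph{Step 1: values at the two ends.} By Proposition \ref{max}(ii), each $f_{a,s}$ is nondecreasing on $[0,\infty)$. Part (iii), applied to translates of $f$, shows that $f_{a,s}(\infty)=\chi_{a,s}$. It also shows that $f_{a,s}(x)\to\chi_{a,s-1}$ for each fixed $x$ as $\lambda\to\infty$. So, with
$$y_{a,s}=\frac{\chi_{a,s+1}\chi_{a,s-1}}{\chi_{a+1,s}\chi_{a-1,s}},\qquad y_{a,0}=0,$$
we have $Y_{a,s}(\infty)=y_{a,s}$ and $Y_{a,s}(0)=y_{a,s-1}+o(1)$.

The function $\ell_{a,s}$ is the difference of the two monotone functions
$$\log(f_{a+1,s}f_{a-1,s}+f_{a,s+1}f_{a,s-1})\quad\text{and}\quad\log(f_{a+1,s}f_{a-1,s}).$$
By Proposition \ref{max}(i), each of them increases by at most $C$ on $[0,\infty)$. Hence $\ell_s$ has total variation at most $C$. Its variation on any fixed interval $[0,R]$ is $o(1)$.

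\medskip
\noindent\emph{Step 2: an antisymmetric pairing.} For even vector-valued functions put
$$B(\phi,\psi)=\int_0^\infty(\phi\cdot d\psi-\psi\cdot d\phi).$$
Let $K$ be an even, integrable, symmetric matrix kernel. Suppose that $\phi,\psi$ are bounded, continuous and of bounded variation. Then
$$\int_0^\infty(K*\phi)\cdot d\psi-\int_0^\infty\phi\cdot d(K*\psi)=\iint\bigl(1_{x>0}-1_{y>0}\bigr)\,K(x-y)\phi(y)\cdot d\psi(x)\,dy .$$
Only pairs $x,y$ of opposite signs contribute. So the right side is at most $2\|\phi\|_\infty\int_0^\infty\bar K(x)\,|d\psi(x)|$ in absolute value, where $\bar K(x)=\int_x^\infty\|K\|$.

By Step 1 this is $o(1)$ when $\phi,\psi$ are among the $\ell_s$. For such functions, therefore, $B(K*\phi,\psi)=B(\phi,K*\psi)+o(1)$. Take $K=G$ and $K=NG$, and use \eqref{green} and the antisymmetry of $B$. For $s\ge1$ we get
\be\label{cancel}
B(\ell_s,\tau_s)=o(1),\qquad B(\ell_s,N\tau_s)=o(1),\qquad B(\ell_s,\tau_{s+1})+B(\ell_{s+1},\tau_s)=o(1).
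\ee

\medskip
\noindent\emph{Step 3: summing over $s$.} Let
$$\Rc(Y)=\int_0^Y\Bigl(\frac{\log(1+y)}y-\frac{\log y}{1+y}\Bigr)dy,\qquad\text{so that}\quad \Rc(\infty)=\frac{\pi^2}3 .$$
Then $B(\ell_s,\log Y_s)=\sum_a[\Rc(Y_{a,s})]$. Sum this over $1\le s\le S$. The right side telescopes, by Step 1. On the left we substitute $\log Y_s=\tau_{s+1}+\tau_{s-1}-N\tau_s$ and use \eqref{cancel}. The result is
$$B(\ell_1,\tau_0)+B(\ell_S,\tau_{S+1}-\tau_S)=\sum_a\Rc(y_{a,S})+o(1).$$

Here $\tau_0$ may be $-\infty$ at the origin. This does no harm, because
\be\label{small}
0\le\ell_{a,1}\le Y_{a,1}\le\chi_{a,2}\,e^{\tau_{a,0}} .
\ee
The same bound gives $[\ell_1\cdot\tau_0]=o(1)$. Put $I_\lambda=\int_0^\infty\ell_1\cdot d\tau_0$. Integrating by parts, $B(\ell_1,\tau_0)=2I_\lambda+o(1)$.

Write $\tau_{S+1}-\tau_S=\eta+r_S$, and integrate by parts in the second term as well:
\be\label{sumrule}
2I_\lambda=\sum_a\Rc(y_{a,S})+\eta\cdot[\ell_S]-[\ell_S\cdot r_S]+2\int_0^\infty r_S\cdot d\ell_S+o(1).
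\ee

\medskip
\noindent\emph{Step 4: large $S$.} We claim that $\sup_{\lambda,x}|r_S(x)|\to0$ as $S\to\infty$. Fix $a$ and put $\sigma_s=\tau_{a,s}-s\eta_a$. By Proposition \ref{max}(i) and \eqref{weyl}, the $\sigma_s$ with $s\ge1$ are uniformly bounded. As noted in the proof of that proposition, they are uniformly Lipschitz. The same bounds give $Y_{a,s}\ge C^{-1}e^{s(\xi_a-\xi_{a+1})}$ for $s\ge2$. Equation \eqref{sys} can be written as
$$\sigma_s=k*(\sigma_{s+1}+\sigma_{s-1})+k*\log(1+1/Y_{a,s}),$$
and the last term tends to $0$ uniformly as $s\to\infty$.

If the claim failed, we could translate in $s$ and $x$ and pass to a limit. This would give a bounded, continuous, nonconstant solution of $\sigma_s=k*(\sigma_{s+1}+\sigma_{s-1})$ on $\Z\times\R$. That is a harmonic function for a random walk whose steps generate the abelian group $\Z\times\R$. By the Choquet--Deny theorem \cite{CD} it is constant, a contradiction.

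Now let $\lambda\to\infty$ in \eqref{sumrule}, and then $S\to\infty$. We treat the four terms in order.
\begin{itemize}
\item Since $y_{a,S}\to\infty$, the first term tends to $(n-1)\pi^2/3$.
\item By Step 1, $[\ell_{a,S}]\to\log\frac{1+y_{a,S}}{1+y_{a,S-1}}$. By \eqref{weyl} this tends to $\xi_a-\xi_{a+1}$. So the second term tends to $\sum_a\eta_a(\xi_a-\xi_{a+1})=|\xi|^2$.
\item At both ends, the limiting values of $\ell_S$ are $O(S)$ and those of $r_S$ are $O(e^{-\epsilon S})$. So the third term tends to $0$.
\item The fourth term is at most $C\sup|r_S|$ in absolute value, and tends to $0$ by the claim.
\end{itemize}
Hence $2I_\lambda\to\frac{\pi^2}3(n-1)+|\xi|^2$.

\medskip
\noindent\emph{Step 5: conclusion.} By \eqref{green} and the definition of $I_\lambda$,
$$\lambda\log f_{1,1}(0)=2\sum_a\int_0^\infty\lambda G_{1a}\,\ell_{a,1}\,dx,\qquad 2I_\lambda=2\sum_a\int_0^\infty\lambda(-\mu_a')\,\ell_{a,1}\,dx .$$
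By \eqref{small}, a fixed interval $[0,R]$ contributes $o(1)$ to both. Beyond $R$, the ratio $-\mu_a'/G_{1a}$ is as close to $\nu$ as we please, if $R$ is large. Both integrands are nonnegative, so $\lambda\log f_{1,1}(0)$ has the limit $\lim 2I_\lambda/\nu$.
\end{proof}

\begin{thm}\label{main}
Let $0<\theta\le1$ and $\theta<n/2$. For every $A$ with positive eigenvalues, $\Lambda=\lim_MZ_M^{1/M}$ satisfies $\kappa(\theta)^{2L}\le\Lambda\le\tr(A)\,\kappa(\theta)^{2L}$. As $L\to\infty$,
$$\log\Lambda=2L\log\kappa(\theta)+\frac1{2L\sin\gamma\theta}\left(\frac{\pi(n-1)}6+\frac{|\xi|^2}{2\pi}\right)+o\!\left(\frac1L\right),$$
locally uniformly in $\xi$. The theorem of Section \ref{intro} is the case $\theta=1$.
\end{thm}

\begin{proof}
The bounds follow from Lemma \ref{growth}, Theorem \ref{exact} and Proposition \ref{max}(i).

For regular $A$, apply Proposition \ref{univ} with $\lambda=L$ and $\mu_a=-\log b^\theta_a$. By \eqref{bdef} and \eqref{G1}, $\nu=4\pi\sin\gamma\theta$. This gives the stated expansion.

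The function $L(\log\Lambda-2L\log\kappa(\theta))$ is invariant under permutations of $\xi$. It is convex in $\xi$, because $Z_M$ is a positive combination of exponentials of linear forms. Convex functions that converge on a dense set converge locally uniformly. This covers all $\xi$.
\end{proof}

\section{Honeycombs on simple surfaces}

In this section $\theta=1$ and $n\ge3$.

\subsection{Plane}

Cut $m_{L,M}$ along a ray and remove the turns at both ends of the segments. What remains is a planar piece with $2LM$ crossings and $2M+4L$ loose ends. Let $F_{L,M}$ be its number of edge-$n$-colorings, with the loose ends colored freely.

\begin{cor}\label{plane}
We have $F_{L,M}^{1/(2LM)}\to\kappa_n$ as $L,M\to\infty$. In particular, Baxter's formula for the honeycomb holds.
\end{cor}

\begin{proof}
The numbers $F_{L,M}$ are submultiplicative in each index. So the limit exists, and we may compute it by letting $M\to\infty$ first. Since $F_{L,M}\ge\Tr(m_{L,M},I)$, the limit is at least $\kappa_n$.

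Some coloring of the loose ends has at least $n^{-2M-4L}F_{L,M}$ extensions. Reflect the piece in a line parallel to the segments, and reverse all arrows. Glue the two copies along both cut sides. Any two extensions combine to a coloring of $M$ circles crossed by $4L$ segments, with fixed balanced states at the two ends.

So $(n^{-2M-4L}F_{L,M})^2$ is at most the absolute value of an entry of $T^M$ on $\Hc$, with $2L$ in place of $L$. It follows that
$$\lim_MF_{L,M}^{1/M}\le n^2\Lambda_{2L}(I)^{1/2}\le n^{5/2}\kappa_n^{2L}.\qedhere$$
\end{proof}

\subsection{Annulus}\label{annulus}

Choose an edge-$n$-coloring of $m_{L,M}$ uniformly at random. Let $h_c$ be the number of edges of color $c$ that cross the ray, minus $M/n$. The vector $h$ is the change of the height function from one end of the annulus to the other, and
$$\mathbb E\,e^{\xi\cdot h}=\frac{\Tr(m_{L,M},A)}{\Tr(m_{L,M},I)} .$$
Let $\rho=M/(2L\sin\frac{2\pi}n)$ be the ratio of length to circumference.

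\begin{cor}\label{gauss}
If $L\to\infty$ and $M\to\infty$ sufficiently fast in terms of $L$, then
$$\frac1\rho\log\mathbb E\,e^{\xi\cdot h}\longrightarrow\frac{|\xi|^2}{2\pi}\qquad\text{for all $\xi$ with }\textstyle\sum\xi_c=0 .$$
Consequently $h/\rho$ satisfies a large deviation principle with speed $\rho$ and rate function $\frac\pi2|y|^2$ on the hyperplane $\sum y_c=0$.
\end{cor}

\begin{proof}
Theorem \ref{main} and a diagonal argument give the limit on a countable dense set of $\xi$. Convexity gives it for all $\xi$. The last statement is the G\"artner--Ellis theorem.
\end{proof}

We can compare this with the $n$-dimer model on a square grid cylinder of the same ratio $\rho$. By the annulus computation of \cite{DKS}, the scaling limit of $\det\tilde K(A)/\det\tilde K(I)$ is
$$\prod_{c=1}^n\prod_{j\ge0}\frac{(1+e^{\xi_c}q^{2j+1})(1+e^{-\xi_c}q^{2j+1})}{(1+q^{2j+1})^2},\qquad q=e^{-\pi/(2\rho)} .$$
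As $\rho\to\infty$, its logarithm is asymptotic to
$$\frac\rho\pi\sum_c\int_0^\infty\log\frac{(1+e^{\xi_c-y})(1+e^{-\xi_c-y})}{(1+e^{-y})^2}\,dy=\rho\,\frac{|\xi|^2}{2\pi}.$$
This is the limit in Corollary \ref{gauss}, with the same constant.

\subsection{Pair of pants}

Let $n=3$. Apart from loops, the reduced webs on a pair of pants are honeycombs indexed by Eisenstein integers \cite{DKS}. Their traces for the identity connection enter the probability measure on reduced webs. The web $W_j$ with positive integer index $j$ is a triangular piece of honeycomb with $j^2$ vertices, glued to its mirror image along its $3j$ loose ends.

\begin{cor}
We have $\log\Tr(W_j,I)=j^2\log\kappa_3+o(j^2)$.
\end{cor}

\begin{proof}
Let $F$ be the number of colorings of the triangular piece with free ends. The trace is a sum of $3^{3j}$ squares of nonnegative numbers whose sum is $F$. So it lies between $3^{-3j}F^2$ and $F^2$.

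Counts with free ends are submultiplicative when a piece is cut into parts. Cut the triangle into large pieces of the kind in Corollary \ref{plane}, and also cut a much larger such piece into triangles. In both cases only a small fraction of the vertices is left over. This gives $\log F=\frac12j^2\log\kappa_3+o(j^2)$.
\end{proof}

\section{Appendix: spin chains}

Let $n\ge2$ and let $H_M=\sum_{j=1}^{M-1}P_{j,j+1}$ act on $V^{\otimes M}$. This is the $\mathrm{SU}(n)$ Heisenberg antiferromagnet, and $A$ plays the role of an external field. With $\Psi=\Gamma'/\Gamma$, put
$$e_n=1-\frac2n\bigl(\Psi(1)-\Psi(1/n)\bigr).$$

\begin{thm}\label{chain}
Let $\beta>0$, and let $f$ be the solution with boundary values $e^{-2\pi\beta G_{1a}}$. Then
$$\lim_{M\to\infty}\frac1M\log\tr\bigl(A^{\otimes M}e^{-\beta H_M}\bigr)=-\beta e_n+\log f_{1,1}(0).$$
As $\beta\to\infty$ with $A$ fixed,
$$\beta\log f_{1,1}(0)\longrightarrow\frac n{2\pi}\left(\frac{\pi(n-1)}6+\frac{|\xi|^2}{2\pi}\right).$$
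In particular the ground state energy per site is $e_n$.
\end{thm}

\begin{proof}
Take $\theta=\beta/(2L)$ and let $L\to\infty$. We have $\kappa(0)=1$ and $\kappa'(0)=-e_n$. By \eqref{bdef} and \eqref{G1}, $(b^\theta_a)^L\to e^{-2\pi\beta G_{1a}}$. So Theorem \ref{exact} and Proposition \ref{max}(iii) give
$$\log\Lambda\longrightarrow-\beta e_n+\log f_{1,1}(0).$$
On the other hand, $X_M$ is the partial trace over $V_0$ of
$$U_M=\Tc\Tc^T=1-2\theta(P_{01}+H_M)+O(\theta^2).$$
By \eqref{rows}, for fixed $M$ we get $n^{-L}Z_M\to e^{-\beta/n}\tr(A^{\otimes M}e^{-\beta H_M})$. It remains to exchange the limits in $L$ and $M$.

Let $\theta\le\frac1{20}$. We claim that for every $M$ there is a positive definite $D$, not acting on $V_0$, with
$$(1-10\theta)D\le U_M\le(1+10\theta)D.$$
This holds for $M=0$. Write $U_M=(P_{01}-\theta)U'(P_{01}-\theta)$, where $U'$ involves $V_0$ and the sites $2,\dots,M$. By induction, $U'=D^{1/2}(1+E)D^{1/2}$ with $\|E\|\le\frac12$, where $D$ commutes with $P_{01}$. The operator $\tilde E=P_{01}EP_{01}$ does not act on $V_0$, and
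$$U_M=D^{1/2}(1-\theta P_{01})(1+\tilde E)(1-\theta P_{01})D^{1/2}.$$
The product of the three middle factors differs from $1+\tilde E$ by at most $5\theta$ in norm, and $1+\tilde E\ge\frac12$. So the claim holds for $M$, with $D^{1/2}(1+\tilde E)D^{1/2}$ in place of $D$.

Taking the partial trace, we see that $U_M$ lies between $e^{-C\theta}X_M/n$ and $e^{C\theta}X_M/n$, with $C$ an absolute constant. Apply this to the last $M'$ of $M+M'$ sites, conjugate by the remaining factors of $\Tc$, and take the partial trace again:
$$e^{-C\theta}\,\frac{X_M}n\otimes\frac{X_{M'}}n\le\frac{X_{M+M'}}n\le e^{C\theta}\,\frac{X_M}n\otimes\frac{X_{M'}}n .$$
Thus $\log(n^{-L}Z_M)$ is additive in $M$ up to an error $C\beta$. By Lemma \ref{growth},
$$\Bigl|\log\Lambda-\frac1M\log(n^{-L}Z_M)\Bigr|\le\frac{C\beta}M .$$
Letting $L\to\infty$ and then $M\to\infty$ proves the first formula.

For regular $A$, the second formula is Proposition \ref{univ} with $\lambda=\beta$, $\mu_a=2\pi G_{1a}$ and $\nu=2\pi\gamma$. It extends to all $A$ by convexity, as in Theorem \ref{main}.
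\end{proof}

For $n=2$ we have $G_{11}=k$ and $e_2=1-2\log2$. Write $Y_s$ for $Y_{1,s}$ and set $Y_0=0$. The system \eqref{sys} becomes
$$\log Y_s=-2\pi\beta k\,\delta_{s,1}+k*\log\bigl((1+Y_{s+1})(1+Y_{s-1})\bigr),\qquad \log f_{1,1}(0)=\int k\log(1+Y_1).$$
These are the equations of \cite{Gau,Tak} for the isotropic chain.

\end{document}
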